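\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\Unif}{\mathrm{U}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{Remark}{\bf Remark}
\numberwithin{equation}{section}

\title{Emergence of the Schwarzian field theory\\ from a random chord diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the metric that a random chord diagram induces on its circle, the distance between two points being the number of chords that separate them. Let the diagram be uniform among those with $n$ chords and $m$ crossings, where $m/n^{3/2}\to c\in(0,\infty)$. We show that the rescaled metric has a random limit, given by the Schwarzian field theory with parameter $\sigma^2=2/c^2$, and that the chords, suitably drawn, recover the metric of the hyperbolic plane. The same holds when each crossing has weight $q$ and $2n(1-q)^2\to\sigma^2$, as predicted in the theory of the double-scaled Sachdev--Ye--Kitaev (SYK) model. For the SYK model with $N$ fermions and interaction order $N^{10/21}\ll p\ll N^{1/2}$, we deduce the Schwarzian limit of the low-temperature correlation functions and the $\sinh\sqrt E$ law at the spectral edge. The analysis starts from the Touchard--Riordan formula and Jacobi's triple product identity.

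\medskip
\noindent\emph{Keywords:} chord diagram, crossing, scaling limit, Schwarzian field theory, SYK model

\noindent\emph{MSC:} 60C05, 60F17, 05A16, 33D45, 60B20
\end{abstract}

\section{Introduction}

Mark the points $1,\dots,2n$ on a circle and join them in pairs by $n$ chords. The result is a \emph{chord diagram} $D$, and $\crs(D)$ is the number of its pairs of crossing chords. The marked points cut the circle into \emph{gaps}: gap $a$ follows the point $a$, and gap $0$ is the same as gap $2n$. The \emph{chord distance} $d(a,b)$ is the number of chords separating gap $a$ from gap $b$. For example, the diagram $\{1,4\},\{2,6\},\{3,5\}$ has two crossings, $d(0,3)=3$, and $d(2,5)=1$. We consider two distributions on the diagrams with $n$ chords. The first, $\Unif_{n,m}$, is uniform on the diagrams with $m$ crossings. The second is
\[
\Prob_{n,q}(D)=\frac{q^{\crs(D)}}{T_n(q)},\qquad T_n(q)=\sum_D q^{\crs(D)},\qquad 0<q<1 .
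\]

Touchard \cite{Touchard} and Riordan \cite{Riordan} expressed $T_n(q)$ as an alternating sum, and Ismail, Stanton and Viennot \cite{ISV} identified it as a moment of the $q$-Hermite weight. Flajolet and Noy \cite{FN} used the sum to prove a central limit theorem for the number of crossings. Acan and Pittel \cite{AP} saw that the cancellation in the sum is governed by a theta series at $q=m/(m+n)$, which Jacobi's identity turns into a product. This let them count the diagrams with up to about $(2/\pi^2)n\log n$ crossings and find a giant component in the intersection graph. They also split a diagram into a Catalan path and an inversion sequence, and obtained a lower bound for $m=o(n^{3/2})$ from a local limit theorem for truncated geometric variables. They did not study the chord distance.

The distribution $\Prob_{n,q}$ also arises from the Sachdev--Ye--Kitaev (SYK) model, a random Hamiltonian with $p$-body interactions among $N$ fermions. When $p^2/N$ converges, its moments tend to $T_n(q)$ with $q=\lim e^{-2p^2/N}$. This was found for spin systems by Erd\H{o}s and Schr\"oder \cite{ES}, and for fermions by Cotler et al.\ \cite{Cotler} and Feng, Tian and Wei \cite{FTW}. Berkooz, Narayan and Sim\'on \cite{BNS} and Berkooz et al.\ \cite{BINT} showed that the correlation functions in this \emph{double-scaled} limit are joint Laplace transforms of chord distances.

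According to Kitaev (see \cite{KS}) and Maldacena and Stanford \cite{MS}, the SYK model at low temperature is described by a random diffeomorphism of the circle, the \emph{Schwarzian field theory}. The same theory describes the boundary of the hyperbolic disc in Jackiw--Teitelboim gravity. Bagrets, Altland and Kamenev \cite{BAK} related it to Brownian motion in an exponential potential. Stanford and Witten \cite{SW} computed its partition function, and Mertens, Turiaci and Verlinde \cite{MTV} its correlation functions.

A rigorous construction was given by Bauerschmidt, Losev and Wildemann \cite{BLW}, following a proposal of Belokurov and Shavgulidze \cite{BS}. Let $\T=\mathbb R/\mathbb Z$, let $\xi$ be $\sigma$ times a standard Brownian bridge, and let $\Theta$ be independent and uniform on $\T$. Weight the law of the diffeomorphism
\[
\varphi(t)=\Theta+\int_0^te^{\xi(u)}\,du\Big/\int_0^1e^{\xi(u)}\,du
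\]
by $\exp\bigl(2\pi^2\sigma^{-2}\int_0^1\varphi'(u)^2\,du\bigr)$. The resulting measure is invariant under post-composition with the M\"obius maps of the circle, and its quotient by this group is finite \cite{BLW}. Normalized to mass one, the quotient is the Schwarzian field theory with parameter $\sigma^2$. The M\"obius class of $\varphi$ is encoded by the continuous function
\begin{equation}\label{Lambda}
\Lambda(s,t)=\frac{|\sin\pi(\varphi(t)-\varphi(s))|}{\pi\sqrt{\varphi'(s)\varphi'(t)}},\qquad s,t\in\T .
\end{equation}
Geometrically, $2\log\Lambda(s,t)$ is a renormalized length of the hyperbolic geodesic from $\varphi(s)$ to $\varphi(t)$. Losev \cite{Losev} proved the formulas of \cite{MTV} for the negative moments of $\Lambda$ along non-crossing geodesics.

Does a random chord diagram converge to this object? Physicists have matched the limits of two-point and four-point functions with the Schwarzian ones \cite{BNS,BINT}, and Lin \cite{Lin} and Lin and Stanford \cite{LS} interpreted the chord distance as a geodesic length. This led to the prediction that, as $q\to1$, the diagram reproduces both the hyperbolic disc and the Schwarzian theory on its boundary. Budd \cite{Budd}, who recently related the chord distance to planar maps, records it as a prediction. We know of no earlier limit theorem for the metric in this regime.

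In this paper we prove the prediction. Let $q=e^{-\lambda}$ and $2n\lambda^2\to\sigma^2$. We show that
\[
\frac1{n\lambda}\exp\Bigl(\frac\lambda2\,d(2ns,2nt)\Bigr)\ \longrightarrow\ \Lambda(s,t)
\]
in distribution, with respect to the uniform norm on $\T^2$ (Theorem \ref{main}). This holds under $\Prob_{n,q}$, and also under $\Unif_{n,m}$ with $m\sim\sqrt2\,n^{3/2}/\sigma$ and $q=m/(m+n)$.

The hyperbolic plane appears through an explicit drawing. Put the $2n$ points on the real line so that gap $a$ has length $q^{d(0,a)}$, and draw the chords as semicircles. We show that $\lambda$ times the number of semicircles separating two points of the upper half-plane tends to their hyperbolic distance (Theorem \ref{bulk}).

We then return to the SYK model itself. For growing $p$, the first-order location of its spectral edge was determined recently by Basu, Kothari and Midha \cite{BKM} and He \cite{He}. For $N^{10/21}\ll p\ll N^{1/2}$, we show that the low-temperature correlation functions of random probe operators converge in probability to the Schwarzian ones, for any number of probes and any pattern of crossings (Theorem \ref{syk}). We also count the eigenvalues in a window of relative width $p^4/N^2$ at the edge. In our range of $p$, this proves the $\sinh\sqrt E$ law predicted in \cite{Cotler,GV,SW}.

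Our method takes two ideas from Acan and Pittel. The first is to resolve the cancellation in the Touchard--Riordan formula by Jacobi's identity. For $m$ of order $n^{3/2}$ the whole theta function is needed, rather than its derivative at the origin, and its modular transformation produces the Schwarzian spectral density. The second is to condition on the Catalan path, which makes the crossings a sum of independent truncated geometric variables. The exact formulas of Section \ref{counting} and their formal limits are known \cite{BNS,BINT,Cotler}, and related limits of weighted paths were proved by Bryc, Kuznetsov and Weso{\l}owski \cite{BKW}. These formulas concern distances from a single gap. The main new step is a martingale estimate showing that the distances from one gap determine all the others, by the rule that holds in hyperbolic geometry.

Section \ref{counting} finds the limit of the distances from a fixed gap. Section \ref{bounds} proves the estimates that extend it to all pairs of gaps and to a fixed number of crossings. The limit theorems are in Section \ref{limit}, and the SYK model is treated in Section \ref{sec:syk}. We end with some open questions.

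\section{Counting weighted chord diagrams}\label{counting}

In Sections \ref{counting}--\ref{limit} we assume that
\begin{equation}\label{regime}
q=e^{-\lambda},\qquad n\to\infty,\qquad 2n\lambda^2\to\sigma^2\in(0,\infty).
\end{equation}
The diagram has distribution $\Prob=\Prob_{n,q}$ unless we say otherwise. The letters $C$ and $\gamma$ denote positive constants that may change from line to line. Extend $d$ to real arguments by periodic bilinear interpolation, and set
\[
\Lambda_n(s,t)=\frac1{n\lambda}\exp\Bigl(\frac\lambda2\,d(2ns,2nt)\Bigr),\qquad s,t\in\T .
\]
Moving a gap by one changes $d$ by one. So rounding $s$ and $t$ to multiples of $1/(2n)$ changes $\Lambda_n$ by a factor $1+O(\lambda)$.

The heights $h_a=d(0,a)$, $0\le a\le 2n$, form a Catalan path $\boldsymbol h$: they are nonnegative, start and end at $0$, and change by $\pm1$. Call $j$ a \emph{down step} if $h_j=h_{j-1}-1$. Reading the points from left to right, at a down step $j$ we close one of the $h_{j-1}$ open chords. Let $Y_j$ be the number of open chords that were opened later than this one. The following encoding is classical, and is a variant of the one in \cite{AP}.

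\begin{Lemma}\label{encoding}
We have $\crs(D)=\sum_jY_j$, the sum being over the $n$ down steps. With $W_n=4^{-n}(1-q)^nT_n(q)$, a Catalan path has probability
\begin{equation}\label{path}
\frac1{4^nW_n}\prod_{j\text{ down}}(1-q^{h_{j-1}})
=\frac1{W_n}\prod_{j=1}^{2n}\frac12\sqrt{1-q^{\max(h_{j-1},h_j)}} .
\end{equation}
Given $\boldsymbol h$, the $Y_j$ are independent, and $\Prob(Y_j=y\mid\boldsymbol h)$ is proportional to $q^y$ for $0\le y<h_{j-1}$.
\end{Lemma}

\begin{proof}
A path and any choice of $Y_j\in\{0,\dots,h_{j-1}-1\}$ determine exactly one diagram. Two chords cross when one is opened first and is closed while the other is open. So each crossing is counted by exactly one $Y_j$. Summing $q^{\sum Y_j}$ over the $Y_j$ gives the left side of \eqref{path} and the conditional law. The two sides of \eqref{path} agree because the path goes from $h-1$ to $h$ as often as from $h$ to $h-1$.
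\end{proof}

Let $J$ be the symmetric matrix indexed by $h\ge0$ whose nonzero entries are $J_{h,h-1}=J_{h-1,h}=\frac12\sqrt{1-q^h}$. Thus $W_n=(J^{2n})_{0,0}$. Define $Q_h(\theta)$ by $Q_0=1$ and $\cos\theta\,Q_h=\sum_{h'}J_{h,h'}Q_{h'}$. These are the normalized continuous $q$-Hermite polynomials in $\cos\theta$. Write $(x;q)_\infty=\prod_{j\ge0}(1-xq^j)$. We use two classical facts, see Ismail \cite[Section 13.1]{Ismail}.

\begin{Theorem}[Rogers, Szeg\H{o}]\label{hermite}
The functions $Q_h$ are orthonormal on $[0,\pi]$ for the weight
\[
w(\theta)=\frac1{2\pi}(q;q)_\infty\,\bigl|(e^{2\ii\theta};q)_\infty\bigr|^2 .
\]
For $-1<x<1$, with absolute and uniform convergence in $\theta,\theta'$,
\begin{equation}\label{mehler}
M_x(\theta,\theta'):=\sum_{h\ge0}x^hQ_h(\theta)Q_h(\theta')
=\frac{(x^2;q)_\infty}{\bigl|(xe^{\ii(\theta+\theta')};q)_\infty\,(xe^{\ii(\theta-\theta')};q)_\infty\bigr|^2}.
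\end{equation}
\end{Theorem}

The recurrence and the orthonormality give
\begin{equation}\label{spectral}
(J^a)_{h,h'}=\int_0^\pi\cos^a\theta\;Q_h(\theta)Q_{h'}(\theta)\,w(\theta)\,d\theta .
\end{equation}
By Jacobi's triple product identity,
\begin{equation}\label{jacobi}
w(\theta)=\frac2\pi\,\sin\theta\sum_{j\ge0}(-1)^jq^{j(j+1)/2}\sin(2j+1)\theta .
\end{equation}
Integrating \eqref{jacobi} against $\cos^{2n}\theta$ term by term yields the Touchard--Riordan formula. We resum the series before integrating. Introduce
\[
A_\lambda=\sqrt{8/\pi}\;\lambda^{3/2}e^{-\pi^2/(2\lambda)},\qquad \rho(k)=2k\sinh(2\pi k),
\]
\[
\mathcal Z_\sigma=\int_0^\infty e^{-\sigma^2k^2/2}\rho(k)\,dk=\Bigl(\frac{2\pi}{\sigma^2}\Bigr)^{3/2}e^{2\pi^2/\sigma^2}.
\]

\begin{Lemma}\label{theta}
Uniformly for $0<k\le\pi/(2\lambda)$,
\begin{equation}\label{wasym}
2\lambda\,w(\lambda k)=(1+O(\lambda))\,A_\lambda\,\rho(k)\,e^{-2\lambda k^2}\,\frac{\sin\lambda k}{\lambda k}.
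\end{equation}
Consequently,
\begin{equation}\label{Wasym}
(q;q)_\infty^3\sim\pi^2\lambda^{-3}A_\lambda,\qquad W_n\sim A_\lambda\mathcal Z_\sigma .
\end{equation}
\end{Lemma}

\begin{proof}
By Poisson summation, the series in \eqref{jacobi} equals
\[
\frac{e^{\lambda/8}}2\sum_{x\in\mathbb Z+1/2}e^{-\lambda x^2/2+\ii x(2\theta-\pi)}
=e^{\lambda/8}\sqrt{\frac\pi{2\lambda}}\,\sum_{r\in\mathbb Z}(-1)^re^{-2(\theta-\pi/2-\pi r)^2/\lambda}.
\]
Pairing $r$ with $-1-r$, we write the last sum as
\[
2e^{-2\theta^2/\lambda}\sum_{r\ge0}(-1)^re^{-\pi^2(2r+1)^2/(2\lambda)}\sinh\frac{2\pi(2r+1)\theta}\lambda .
\]
Now $\sinh(2r+1)y\le(2r+1)e^{2ry}\sinh y$ for $y\ge0$. So, for $0<\theta\le\pi/2$, the $r$-th term is at most $(2r+1)e^{-2\pi^2r^2/\lambda}$ times the term $r=0$ in absolute value. This proves \eqref{wasym}.

For fixed $q$ we have $w(\theta)\sim(2/\pi)(q;q)_\infty^3\theta^2$ as $\theta\to0$. Letting $k\to0$ in \eqref{wasym} gives the first relation in \eqref{Wasym}. Since $w(\pi-\theta)=w(\theta)$,
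\[
W_n=\int_0^{\pi/(2\lambda)}\cos^{2n}(\lambda k)\,2\lambda w(\lambda k)\,dk .
\]
The second relation follows by dominated convergence, as $\cos\theta\le e^{-\theta^2/2}$ on $[0,\pi/2]$.
\end{proof}

\begin{Remark}
In terms of the Catalan number $C_n$, \eqref{Wasym} says that
\[
T_n(q)\sim C_n(1-q)^{-n}(q;q)_\infty^3\;e^{2\pi^2/\sigma^2}.
\]
The cube of the Euler product is the factor found in \cite{AP}. The last factor is the exponential part of the Schwarzian partition function.
\end{Remark}

From now on $\Lambda$ is the random function \eqref{Lambda} with parameter $\sigma^2$. For a positive integer $l$, let
\[
R_l(k,k')=\Bigl(\frac{\sigma^2}2\Bigr)^l\;
\frac{\bigl|\Gamma\bigl(\frac l2+\ii(k+k')\bigr)\,\Gamma\bigl(\frac l2+\ii(k-k')\bigr)\bigr|^2}{2\pi^2\,\Gamma(l)} .
\]
We need the case of Losev's formula \cite{Losev} in which all the geodesics start at one point. In his notation, $1/\Lambda$ is the cross-ratio observable and $\mathcal Z_\sigma$ is the total mass.

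\begin{Theorem}[Losev]\label{losev}
For $0=t_0<t_1<\dots<t_{r+1}=1$ and positive integers $l_1,\dots,l_r$,
\begin{equation}\label{losevformula}
\E\prod_{j=1}^r\Lambda(0,t_j)^{-l_j}
=\frac1{\mathcal Z_\sigma}\int_{\mathbb R_+^{r+1}}\prod_{j=1}^rR_{l_j}(k_{j-1},k_j)
\prod_{j=0}^re^{-(t_{j+1}-t_j)\sigma^2k_j^2/2}\rho(k_j)\,dk_j .
\end{equation}
\end{Theorem}

\begin{Lemma}\label{moments}
Let $t_j$ and $l_j$ be as in Theorem \ref{losev}, and let $a_j$ be integers with $a_j/(2n)\to t_j$. Then
\[
\E\prod_{j=1}^r\Lambda_n\Bigl(0,\frac{a_j}{2n}\Bigr)^{-l_j}\ \longrightarrow\ \E\prod_{j=1}^r\Lambda(0,t_j)^{-l_j}.
\]
The finite-dimensional distributions of $\Lambda_n(0,\cdot)$ on $(0,1)$ converge to those of $\Lambda(0,\cdot)$.
\end{Lemma}

\begin{proof}
Set $a_0=0$, $a_{r+1}=2n$ and $x_j=q^{l_j/2}$. Sum \eqref{path} over the paths with given heights at $a_1,\dots,a_r$, apply \eqref{spectral}, and then sum over these heights by \eqref{mehler}. The expectation on the left becomes
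\begin{equation}\label{exact}
\frac1{W_n}\int_{[0,\pi]^{r+1}}\prod_{j=1}^r(n\lambda)^{l_j}M_{x_j}(\theta_{j-1},\theta_j)
\prod_{j=0}^r(\cos\theta_j)^{a_{j+1}-a_j}\,w(\theta_j)\,d\theta_j .
\end{equation}
The function $\Gamma_q(z)=(1-q)^{1-z}(q;q)_\infty/(q^z;q)_\infty$ tends to $\Gamma(z)$ as $q\uparrow1$, for $\operatorname{Re}z>0$ \cite[Section 1.10]{GR}. For $x=q^{l/2}$, formula \eqref{mehler} reads
\[
M_x(\lambda k,\lambda k')=\frac{(1-q)^{l-3}}{(q;q)_\infty^3}\cdot
\frac{\bigl|\Gamma_q\bigl(\frac l2+\ii(k+k')\bigr)\,\Gamma_q\bigl(\frac l2+\ii(k-k')\bigr)\bigr|^2}{\Gamma_q(l)} .
\]
Put $\widehat M=\frac12A_\lambda(n\lambda)^lM_x$. This kernel has three properties.

First, $\widehat M(\lambda k,\lambda k')=\widehat M(\pi-\lambda k,\pi-\lambda k')\to R_l(k,k')$ for fixed $k,k'\ge0$, by \eqref{Wasym}.

Second, the product in \eqref{mehler} shows that $0<\widehat M(\theta,\theta')\le\widehat M(0,0)=O(1)$ for all $\theta,\theta'$.

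Third, $\widehat M(\pi-\lambda k,\lambda k')\to0$ for fixed $k,k'$. Indeed, $M_x(\pi-\lambda k,\lambda k')=M_{-x}(\lambda k,\lambda k')$. This is at most $1$ once $\lambda(k+k')\le\pi/2$, because every factor in the denominator of \eqref{mehler} then has modulus at least $1$. Also $A_\lambda(n\lambda)^l\to0$.

Split each integral in \eqref{exact} at $\pi/2$, and substitute $\theta_j=\lambda k_j$ or $\theta_j=\pi-\lambda k_j$. By \eqref{wasym}, each $w(\theta_j)\,d\theta_j$ carries a factor $A_\lambda/2$. We absorb $r$ of these factors into the kernels, and the remaining one gives $A_\lambda/(2W_n)\to1/(2\mathcal Z_\sigma)$. Each of the $2^{r+1}$ integrands is then bounded by $C\prod_je^{-\gamma k_j^2}\rho(k_j)$ in absolute value, so dominated convergence applies. The parts that use both substitutions tend to zero. The other two parts are equal, since $2n$ is even, and each tends to one half of \eqref{losevformula}.

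Finally, $|\Gamma(z)|\le\Gamma(\operatorname{Re}z)$ and $\Gamma(l/2)^2\le\pi\Gamma(l)$ give $R_l\le(\sigma^2/2)^l\,\Gamma(l)$. Hence $1/\Lambda(0,t)$ has a finite exponential moment, and the method of moments applies to the vector $(1/\Lambda_n(0,t_j))_j$. The limit has positive coordinates, so we may take reciprocals.
\end{proof}

\section{Bounds for the chord distance}\label{bounds}

Let $X_n(t)=2\log\Lambda_n(0,t)$, so that $X_n(a/2n)=\lambda h_a-2\log(n\lambda)$. Fix $\eps\in(0,1/2)$ and put $I_\eps=[\eps,1-\eps]$. Let $\mathcal E_B$ be the event that $|X_n|\le B$ on $I_\eps$. It depends only on $\boldsymbol h$, and on it
\begin{equation}\label{qh}
q^{h_a}=\frac{e^{-X_n(a/2n)}}{(n\lambda)^2}=O(\lambda^2)=O(1/n),\qquad a/2n\in I_\eps .
\end{equation}
Constants in this section may depend on $\eps$, $B$ and $\sigma$.

\begin{Lemma}\label{tight}
The process $X_n$ converges in distribution to $2\log\Lambda(0,\cdot)$ in $C(I_\eps)$. In particular, $\lim_{B\to\infty}\liminf_n\Prob(\mathcal E_B)=1$.
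\end{Lemma}

\begin{proof}
By Lemma \ref{moments}, only tightness has to be proved. Let $a=\lfloor2n\eps\rfloor$ and $b=2n-a$. The values $X_n(a/2n)$ and $X_n(b/2n)$ are tight. So we may condition on $h_a$ and $h_b$ and assume that both values lie in $[-B,B]$.

By \eqref{path}, the conditional law of $(h_a,\dots,h_b)$ is that of a simple random walk bridge, reweighted by
\[
\Pi=\prod_{a<j\le b}\bigl(1-q^{\max(h_{j-1},h_j)}\bigr)_+^{1/2}\in[0,1].
\]
The bridges have length of order $n$, and $|h_b-h_a|=O(\sqrt n)$. By the invariance principle for bridges (Liggett \cite{Liggett}), the laws of $X_n$ under them form a tight family. In particular, there is $B'$ such that $X_n\ge-B'$ along the bridge with probability at least $1/2$. On that event all the $q^{h_j}$ are $O(1/n)$, so $\Pi\ge\gamma$. The conditional law therefore has density at most $2/\gamma$ with respect to the law of the bridge, and tightness follows.
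\end{proof}

The function $\Lambda$ is determined by $\Lambda(0,\cdot)$. Indeed, we may rotate $\varphi$ so that $\varphi(0)=0$. Then $\Lambda(0,u)^{-2}$ is the derivative of $-\pi\varphi'(0)\cot\pi\varphi(u)$, and the subtraction formula for the cotangent gives
\begin{equation}\label{ptolemy}
\Lambda(s,t)=\Lambda(0,s)\,\Lambda(0,t)\int_s^t\frac{du}{\Lambda(0,u)^2},\qquad0<s\le t<1 .
\end{equation}
The next lemma shows that the random diagram obeys the same rule, up to a small error.

\begin{Lemma}\label{reconstruct}
For large $n$ and every path in $\mathcal E_B$, the following holds with conditional probability at least $1-\exp(-\gamma n^{1/4})$. For all $s\le t$ in $I_\eps$,
\begin{equation}\label{ptolemyn}
\Bigl|\Lambda_n(s,t)-\Lambda_n(0,s)\,\Lambda_n(0,t)\int_s^t\frac{du}{\Lambda_n(0,u)^2}\Bigr|\le C\lambda^{1/4}.
\end{equation}
\end{Lemma}

\begin{proof}
It is enough to consider $s=a/2n$ and $t=b/2n$ with integers $a\le b$. All indices below lie in $2nI_\eps$. Let $K(a,b)$ be the number of chords that are open both at gap $a$ and at gap $b$. Then
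\begin{equation}\label{dK}
d(a,b)=h_a+h_b-2K(a,b).
\end{equation}

Fix $a$ and follow $U_j=q^{K(a,j)}$ for $j\ge a$, revealing the $Y_j$ in order. By \eqref{qh}, $U_a=q^{h_a}=O(\lambda^2)$. Nothing changes at an up step. At a down step $j$, write $h=h_{j-1}$ and $K=K(a,j-1)$. The $K$ chords in question are the oldest of the $h$ open chords. So one of them is closed exactly when $Y_j\ge h-K$. By Lemma \ref{encoding}, this has probability $(q^{h-K}-q^h)/(1-q^h)$, and in that case $U_j-U_{j-1}=(q^{-1}-1)q^K$. The conditional mean of $U_j-U_{j-1}$ is therefore
\begin{equation}\label{drift}
\mu_j=\mathbf 1_{\{j\text{ down}\}}\,(q^{-1}-1)\,\frac{q^{h_{j-1}}}{1-q^{h_{j-1}}}\,(1-U_{j-1}).
\end{equation}
By \eqref{qh}, $0\le\mu_j=O(\lambda^3)$. Hence $\sum_j\mu_j\le C_0\lambda$ for a constant $C_0$.

Stop the martingale $S_j=U_j-U_a-\sum_{a<i\le j}\mu_i$ at the first $j$ with $U_j>2C_0\lambda$. Up to and including that time, the increments of $U$ are nonnegative and $O(\lambda^2)$. So the stopped martingale has increments bounded by some $R=O(\lambda^2)$. The sum of its conditional variances is at most $O(\lambda^2)\sum_j\mu_j$, hence at most some $V=O(\lambda^3)$. Freedman's inequality \cite{Freedman} bounds the probability that its absolute value ever reaches $x$ by
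\[
2\exp\Bigl(-\frac{x^2}{2(V+Rx)}\Bigr).
\]
For $x=\lambda^{5/4}$ this is at most $2\exp(-\gamma\lambda^{-1/2})$. A union bound over $a$ gives the exceptional probability in the statement.

Outside the exceptional event, the stopped process satisfies $U_j\le C_0\lambda+O(\lambda^{5/4})<2C_0\lambda$. So it is never stopped. Then $1-U_{j-1}=1+O(\lambda)$ in \eqref{drift}, and for all $a\le b$,
\[
q^{K(a,b)}=\lambda\sum_{a<j\le b}\mathbf 1_{\{j\text{ down}\}}\,q^{h_{j-1}}+O(\lambda^{5/4}).
\]
Here $\mathbf 1_{\{j\text{ down}\}}=\frac12-\frac12(h_j-h_{j-1})$, and
\[
\lambda q^{h_{j-1}}(h_j-h_{j-1})=q^{h_{j-1}}-q^{h_j}+O(\lambda^4).
\]
The sum of the last expression over $a<j\le b$ is $O(\lambda^2)$. Using \eqref{qh} once more, we get
\[
q^{K(a,b)}=\frac\lambda2\sum_{a<j\le b}q^{h_{j-1}}+O(\lambda^{5/4})
=\frac1{n\lambda}\int_s^t\frac{du}{\Lambda_n(0,u)^2}+O(\lambda^{5/4}).
\]
By \eqref{dK}, $\Lambda_n(s,t)=n\lambda\,\Lambda_n(0,s)\Lambda_n(0,t)\,q^{K(a,b)}$. Since $n\lambda=O(1/\lambda)$, this proves \eqref{ptolemyn}.
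\end{proof}

The distribution $\Unif_{n,m}$ is $\Prob_{n,q}$ conditioned on $\crs(D)=m$. We now show that this conditioning is asymptotically invisible to the path. As in \cite{AP}, we take $q=m/(m+n)$ and use log-concavity.

\begin{Lemma}\label{fixedm}
Let $m/n^{3/2}\to c\in(0,\infty)$ and $q=m/(m+n)$, so that \eqref{regime} holds with $\sigma^2=2/c^2$. Then $\Prob(\crs=m)=\Theta(1/n)$, and the total variation distance between the laws of $\boldsymbol h$ under $\Prob_{n,q}$ and under $\Unif_{n,m}$ tends to zero.
\end{Lemma}

\begin{proof}
Let $v=\sqrt n/\lambda\sim cn$. Fix a real $u$, set $\delta=u/v$, and display the dependence of $W_n$ on $\lambda$. Then
\[
\E\,e^{\delta(\crs-m)}=e^{-\delta m}\Bigl(\frac{1-q}{1-qe^\delta}\Bigr)^n\cdot\frac{W_n(\lambda-\delta)}{W_n(\lambda)} .
\]
Since $nq/(1-q)=m$, the logarithm of the first factor is
\[
\frac{n\delta^2q}{2(1-q)^2}+O\bigl(n|\delta|^3\lambda^{-3}\bigr)=\frac{u^2}2+o(1).
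\]
Both $\lambda$ and $\lambda-\delta$ satisfy \eqref{regime}, and $\delta/\lambda^2\to cu$. By \eqref{Wasym}, the second factor tends to $e^{-\pi^2cu/2}$. So the moment generating function of $(\crs-m)/v$ converges everywhere to that of a normal law, and
\begin{equation}\label{meanvar}
\frac{\E[\crs]-m}v\to-\frac{\pi^2c}2,\qquad\frac{\Var(\crs)}{v^2}\to1 .
\end{equation}

Now condition on the path. The function $g(x)=(x/2)^2/\sinh^2(x/2)$ decreases from $1$ to $0$ on $(0,\infty)$. For a down step from height $h$,
\begin{equation}\label{varY}
\Var(Y_j\mid\boldsymbol h)=\frac q{(1-q)^2}-\frac{h^2q^h}{(1-q^h)^2}=\frac{g(\lambda)-g(\lambda h)}{\lambda^2}.
\end{equation}
By Lemma \ref{tight}, the minimum of $\lambda h_a$ over $a\in2nI_\eps$ tends to infinity in probability, for each $\eps$. Hence $\Var(\crs\mid\boldsymbol h)/v^2$, which is at most $1$, tends to $1$ in probability and in mean. Comparing with \eqref{meanvar}, we see that $\E[\crs\mid\boldsymbol h]$ has variance $o(v^2)$. Therefore, in probability,
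\begin{equation}\label{condmeanvar}
\frac{\E[\crs\mid\boldsymbol h]-m}v\to-\frac{\pi^2c}2,\qquad\frac{\Var(\crs\mid\boldsymbol h)}{v^2}\to1 .
\end{equation}

Call a path \emph{low} if at least $n/2$ of its down steps start at height at most $1/\lambda$. There are at most $4^n$ paths. By \eqref{path} and \eqref{Wasym}, the low ones have total probability at most
\[
(1-e^{-1})^{n/2}/W_n\le e^{-\gamma n}.
\]
For a path that is not low, \eqref{varY} gives $\Var(\crs\mid\boldsymbol h)\ge\gamma v^2$. Also $\E[Y_j^3\mid\boldsymbol h]=O(\lambda^{-3})$. By Lyapunov's theorem, the conditional law of $\crs$ is asymptotically normal along every sequence of such paths.

This law is log-concave with no internal zeros, being a convolution of such laws. For these laws, a central limit theorem with variance tending to infinity implies the local limit theorem, uniformly on $\mathbb Z$ (Bender \cite[Lemma 2]{Bender}). So $v\,\Prob(\crs=m\mid\boldsymbol h)$ is uniformly bounded over the paths that are not low. By \eqref{condmeanvar}, it tends in probability to
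\[
\kappa=(2\pi)^{-1/2}e^{-\pi^4c^2/8}.
\]
The low paths contribute at most $ve^{-\gamma n}$ to its mean, so the convergence holds in $L^1$. It follows that $\Prob(\crs=m)\sim\kappa/v$. It also follows that $\Prob(\crs=m\mid\boldsymbol h)/\Prob(\crs=m)\to1$ in $L^1$, and this ratio is the density of the second law of $\boldsymbol h$ with respect to the first.
\end{proof}

\section{The Scaling Limit}\label{limit}

We can now prove the convergence of the whole metric.

\begin{Theorem}\label{main}
Suppose that either
\begin{itemize}
\item[(a)] the diagram has distribution $\Prob_{n,q}$, where $q=e^{-\lambda}$ and $2n\lambda^2\to\sigma^2\in(0,\infty)$; or
\item[(b)] the diagram has distribution $\Unif_{n,m}$, where $m/n^{3/2}\to c\in(0,\infty)$, and we set $q=e^{-\lambda}=m/(m+n)$ and $\sigma^2=2/c^2$.
\end{itemize}
Then, in distribution in $C(\T^2)$,
\[
\frac1{n\lambda}\exp\Bigl(\frac\lambda2\,d(2ns,2nt)\Bigr)\ \longrightarrow\
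\frac{|\sin\pi(\varphi(t)-\varphi(s))|}{\pi\sqrt{\varphi'(s)\varphi'(t)}},
\]
where $\varphi$ is distributed according to the Schwarzian field theory with parameter $\sigma^2$.
\end{Theorem}

\begin{proof}
Fix $\eps$. By Lemma \ref{fixedm}, the conclusion of Lemma \ref{tight} holds in both cases. Consider the event that $\mathcal E_B$ occurs and \eqref{ptolemyn} fails. In case (a), its probability is at most $\exp(-\gamma n^{1/4})$. In case (b), its probability is $O(n\exp(-\gamma n^{1/4}))$, by the first claim of Lemma \ref{fixedm}. Since $B$ is arbitrary, the left side of \eqref{ptolemyn} tends to zero in probability, uniformly on $I_\eps$.

The map that sends a positive function $x\in C(I_\eps)$ to the function
\[
(s,t)\mapsto x(s)x(t)\Bigl|\int_s^tx(u)^{-2}\,du\Bigr|
\]
is continuous. By Lemma \ref{tight} and \eqref{ptolemy}, $\Lambda_n\to\Lambda$ in distribution in $C(I_\eps^2)$.

It remains to deal with the points near $0$. In both cases the law of the diagram is invariant under cyclic shifts of the labels. Take $\eps=1/10$ and shift by $0$, $\lfloor2n/3\rfloor$ and $\lfloor4n/3\rfloor$. Then $\Lambda_n$ is tight on each of the three corresponding translates of $I_\eps^2$. For any $s,t\in\T$, one of the points $0,1/3,2/3$ is at distance at least $1/6$ from both. So every ball of a small fixed radius in $\T^2$ lies in one of the three translates, and $\Lambda_n$ is tight in $C(\T^2)$. Every subsequential limit has the finite-dimensional distributions of $\Lambda$ on the dense set $(0,1)^2$, and hence has the law of $\Lambda$.
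\end{proof}

The correlation functions of the double-scaled SYK model are expectations of products of the quantities $q^{\Delta d(a,b)}=(n\lambda\,\Lambda_n(a/2n,b/2n))^{-2\Delta}$. Theorem \ref{main} gives their limits, whether or not the pairs of gaps cross.

\begin{Corollary}\label{correlators}
Assume (a). For $1\le j\le r$, let $(s_{j,n},t_{j,n},\Delta_{j,n})\to(s_j,t_j,\Delta_j)$, where $s_j\ne t_j$ in $\T$ and $\Delta_j>0$. Then
\[
\E\prod_{j=1}^r\Lambda_n(s_{j,n},t_{j,n})^{-2\Delta_{j,n}}\ \longrightarrow\ \E\prod_{j=1}^r\Lambda(s_j,t_j)^{-2\Delta_j}\in(0,\infty).
\]
\end{Corollary}

\begin{proof}
The products converge in distribution by Theorem \ref{main}. By cyclic symmetry and Lemma \ref{moments} with $r=1$, every positive moment of $1/\Lambda_n(s_{j,n},t_{j,n})$ is bounded in $n$. By H\"older's inequality, the products are bounded in $L^2$, so their means converge.
\end{proof}

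Next we turn to the interior of the diagram. Place the point $a$ at $x_a\in\mathbb R$, where
\[
x_n=0,\qquad x_{a+1}-x_a=q^{h_a}\quad(1\le a<2n).
\]
Draw each chord as a semicircle in the upper half-plane $\mathbb H$. Let $d_{\mathbb H}$ be the hyperbolic metric of curvature $-1$, and let $N_n(z,z')$ be the number of semicircles that separate $z$ from $z'$.

\begin{Theorem}\label{bulk}
Assume (a) or (b). For all $z,z'\in\mathbb H$, we have $\lambda N_n(z,z')\to d_{\mathbb H}(z,z')$ in probability.
\end{Theorem}

\begin{proof}
The drawing is determined by $\Lambda_n$. By Skorokhod's theorem, we may assume that $\Lambda_n\to\Lambda$ uniformly, almost surely. Then, by \eqref{qh}, locally uniformly on $(0,1)$,
\[
x_{\lfloor2nt\rfloor}\to f(t):=\frac4{\sigma^2}\int_{1/2}^t\frac{du}{\Lambda(0,u)^2}.
\]
The function $f$ is an affine image of $\cot\pi(\varphi(t)-\varphi(0))$, so it is an increasing bijection from $(0,1)$ onto $\mathbb R$. By \eqref{ptolemy},
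\begin{equation}\label{fform}
\Lambda(s,t)=\frac{|f(t)-f(s)|}{\sqrt{f'(s)f'(t)}} .
\end{equation}

Let $y_1,y_2,y_3,y_4$ be distinct real numbers in cyclic order on $\mathbb R\cup\{\infty\}$. Let $a_i$ be the gap that contains $y_i$, so that $a_i/2n\to f^{-1}(y_i)$. The number of chords joining the arc from $y_1$ to $y_2$ with the arc from $y_3$ to $y_4$ is
\[
\tfrac12\bigl(d(a_1,a_3)+d(a_2,a_4)-d(a_1,a_4)-d(a_2,a_3)\bigr),
\]
as one checks chord by chord. By \eqref{fform}, $\lambda$ times this number tends to
\[
\log\frac{|y_3-y_1|\,|y_4-y_2|}{|y_4-y_1|\,|y_3-y_2|} .
\]
This is the mass of the corresponding box for the M\"obius-invariant measure $(y-x)^{-2}\,dx\,dy$, $x<y$, on the unoriented geodesics of $\mathbb H$. Hence $\lambda$ times the counting measure of the semicircles converges vaguely to that measure.

The geodesics separating $z$ from $z'$ form a relatively compact set whose boundary has measure zero. To find its measure, we may take $z=\ii$ and $z'=\ii e^\ell$, where $\ell=d_{\mathbb H}(z,z')$. The set then consists of the pairs $x=-e^{r-u}$, $y=e^{r+u}$ with $0<r<\ell$ and $u\in\mathbb R$. Its measure is
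\[
\int_0^\ell\int_{\mathbb R}\frac{du\,dr}{2\cosh^2u}=\ell.\qedhere
\]
\end{proof}

\section{The SYK Model}\label{sec:syk}

Let $N$ be even, and let $\psi_1,\dots,\psi_N$ be Hermitian matrices of size $2^{N/2}$ with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. Write $\tr$ for the normalized trace. For a set $I\subseteq[N]$ of even size, let $\Psi_I=\ii^{|I|/2}\prod_{i\in I}\psi_i$, with the factors in increasing order. Then $\Psi_I$ is Hermitian, and
\begin{equation}\label{clifford}
\Psi_I^2=1,\qquad\Psi_I\Psi_{I'}=(-1)^{|I\cap I'|}\Psi_{I'}\Psi_I,\qquad\tr\Psi_I=0\quad(I\ne\emptyset).
\end{equation}
The SYK Hamiltonian of even order $p$ is
\[
H=\binom Np^{-1/2}\sum_{|I|=p}g_I\Psi_I,
\]
where the $g_I$ are independent standard Gaussians. In this section $N\to\infty$ and
\[
N^{10/21}\ll p\ll N^{1/2},\qquad\lambda=\frac{2p^2}N,\qquad q=e^{-\lambda},\qquad E_*=\frac2{\sqrt{1-q}} .
\]
The conditions on $p$ mean that $\lambda\to0$ and $p\lambda^{10}\to\infty$.

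The usual chord expansion \cite{ES,FTW} gives the limit of each fixed diagram. We need it with a small \emph{relative} error, for diagrams of growing size.

\begin{Lemma}\label{signs}
Fix $C_0>1$. Let $\mathcal G$ be a graph with at most $L=C_0\lambda^{-3}$ vertices. For each vertex $v$, choose independently a uniform subset $I_v\subseteq[N]$ of size $p_v$, where $p/C_0\le p_v\le C_0p$. Then, uniformly in $\mathcal G$ and the $p_v$,
\[
\E\prod_{uv\in\mathcal G}(-1)^{|I_u\cap I_v|}=(1+o(1))\,e^{-\Sigma},\qquad\Sigma=\sum_{uv\in\mathcal G}\frac{2p_up_v}N ,
\]
where the product and the sum are over the edges.
\end{Lemma}

\begin{proof}
Put each element of $[N]$ into $I_v$ independently with probability $\alpha_v=p_v/N$, and condition on the sizes. By Fourier inversion, the expectation equals
\begin{equation}\label{fourier}
\int F(\boldsymbol\theta)^Ne^{-\ii\sum_vp_v\theta_v}\,d\boldsymbol\theta\Big/\prod_vb_v,
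\qquad b_v=\int f_v(\theta)^Ne^{-\ii p_v\theta}\,d\theta .
\end{equation}
Here every variable runs over $[-\pi,\pi]$, $f_v(\theta)=1-\alpha_v+\alpha_ve^{\ii\theta}$, and
\[
F(\boldsymbol\theta)=\sum_S(-1)^{e(S)}\prod_{v\in S}\alpha_ve^{\ii\theta_v}\prod_{v\notin S}(1-\alpha_v),
\]
with $e(S)$ the number of edges inside the vertex set $S$.

Let $\zeta=Lp/N$, so that $N\zeta^3=O(\lambda^{-7}/p)=o(1)$. Separating the sets with $|S|\ge3$, we find
\[
F=\prod_vf_v(\theta_v)-2\sum_{uv\in\mathcal G}\alpha_u\alpha_ve^{\ii(\theta_u+\theta_v)}+O(\zeta^3),
\qquad\prod_vf_v(\theta_v)=1+O(\zeta).
\]
Since $N\alpha_u\alpha_v=O(\lambda)$ and all degrees are at most $L$, it follows that
\[
F^N=e^{-\Sigma+\eta}\prod_vf_v(\theta_v)^N,\qquad|\eta|\le C\lambda L\sum_v|\theta_v|+o(1).
\]

By Stirling's formula and Laplace's method, both $b_v$ and $\int|f_v|^N\,d\theta$ are equal to
\[
(1+O(1/p))\sqrt{\frac{2\pi}{p_v(1-\alpha_v)}} .
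\]
So the measure $\nu_v(d\theta)=|f_v(\theta)|^N\,d\theta/b_v$ has mass between $1$ and $1+O(1/p)$. Moreover, $|f_v(\theta)|^N\le e^{-\gamma p\theta^2}$ and $\lambda L=o(\sqrt p)$, whence
\[
\int e^{C\lambda L|\theta|}\,\nu_v(d\theta)=1+O\bigl(1/p+\lambda L/\sqrt p\bigr).
\]
If $\eta$ were zero, \eqref{fourier} would be exactly $e^{-\Sigma}$. The relative error is therefore at most
\[
\int(e^{|\eta|}-1)\prod_v\nu_v(d\theta_v)\le\exp\Bigl(o(1)+O\bigl(L/p+\lambda L^2/\sqrt p\bigr)\Bigr)-1 .
\]
This is $o(1)$, because $\lambda L^2=O(\lambda^{-5})=o(\sqrt p)$.
\end{proof}

Fix $\sigma>0$ and take the inverse temperature $\beta=\sigma^2/(\lambda^2E_*)$. Following \cite{BNS,BINT}, we use as probes SYK matrices $V_1,\dots,V_r$, independent of each other and of $H$. Their even orders $p_j$ satisfy $p_j/p\to\Delta_j\in(0,\infty)$. Fix distinct times $s_1,t_1,\dots,s_r,t_r\in(0,1)$, and list them as $\tau_1<\dots<\tau_{2r}$. Put $V^{(i)}=V_j$ if $\tau_i\in\{s_j,t_j\}$, and define
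\[
Z=\tr e^{-\beta H},\qquad
G=\tr\Bigl(e^{-\beta\tau_1H}\,V^{(1)}\,e^{-\beta(\tau_2-\tau_1)H}\,V^{(2)}\cdots V^{(2r)}\,e^{-\beta(1-\tau_{2r})H}\Bigr).
\]
The ratio $G/Z$ is the thermal correlation function for a single sample of the disorder.

\begin{Theorem}\label{syk}
Suppose that $N^{10/21}\ll p\ll N^{1/2}$. Then, in probability,
\[
\frac{2e^{-\beta E_*}}{A_\lambda}\,Z\ \longrightarrow\ \Bigl(\frac{2\pi}{\sigma^2}\Bigr)^{3/2}e^{2\pi^2/\sigma^2},
\qquad
\frac GZ\,\prod_{j=1}^r\Bigl(\frac{\sigma^2}{2\lambda}\Bigr)^{2p_j/p}\ \longrightarrow\ \E\prod_{j=1}^r\Lambda(s_j,t_j)^{-2\Delta_j}.
\]
\end{Theorem}

\begin{proof}
We estimate the mean and the variance of $G$. The case $r=0$ covers $Z$.

Expand the exponentials and apply Wick's formula. Only terms with an even number $2n$ of factors $H$ survive. Let $a(t)$ be the number of these factors that precede the probe at time $t$. The coefficient of a term is $\beta^{2n}/(2n)!$ times a multinomial probability, under which $a(t)$ is the number of $2n$ independent uniform points of $[0,1]$ that lie in $[0,t]$.

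A Wick pairing consists of a diagram $D$ on the factors $H$ and one chord for each $V_j$. The chord of $V_j$ crosses $d(a(s_j),a(t_j))$ chords of $D$. By \eqref{clifford}, the value of the pairing is the expectation in Lemma \ref{signs} for the intersection graph of all $n+r$ chords. Note that $\beta^2=\Theta(\lambda^{-3})$, and that the crossings between probes contribute $e^{-O(\lambda)}$. So, uniformly for $n\le3\beta^2$, the value is
\[
(1+o(1))\,q^{\crs(D)}\prod_jq^{(p_j/p)\,d(a(s_j),a(t_j))} .
\]
For every $n$, both the true value and this approximation are $O(1)$. The terms with $n>3\beta^2$ thus contribute $O\bigl(\sum_{n>3\beta^2}(\beta^2/2)^n/n!\bigr)=O(1)$ to either sum. Put $x=\beta E_*=\sigma^2/\lambda^2$. Since $T_n(q)=E_*^{2n}W_n$, we obtain
\begin{equation}\label{EG}
\E G=(1+o(1))\sum_{n\ge0}\frac{x^{2n}}{(2n)!}\,W_n\;\E\prod_jq^{(p_j/p)\,d(a(s_j),a(t_j))}+O(1),
\end{equation}
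where $D$ has distribution $\Prob_{n,q}$ and is independent of $a(\cdot)$.

In \eqref{EG}, both $W_n$ and the product lie in $[0,1]$. By the Poisson and binomial tail bounds, the terms with $|2n-x|>x^{5/6}$, or with $|a(\tau_i)-2n\tau_i|>x^{5/6}$ for some $i$, contribute at most $\exp(x-\gamma\lambda^{-4/3})$. For the remaining terms, $2n\lambda^2\to\sigma^2$ and $a(\tau_i)/2n\to\tau_i$. Lemma \ref{theta} and Corollary \ref{correlators} hold along every such sequence, and hence uniformly over these terms. Using $\sum_nx^{2n}/(2n)!\sim e^x/2$ and $n\lambda\sim\sigma^2/(2\lambda)$, we get
\begin{equation}\label{EGasym}
\E G\sim\frac{e^x}2\,A_\lambda\mathcal Z_\sigma\prod_j\Bigl(\frac{2\lambda}{\sigma^2}\Bigr)^{2p_j/p}\;\E\prod_j\Lambda(s_j,t_j)^{-2\Delta_j}.
\end{equation}
The right side is $\exp(x-O(1/\lambda))$, so the discarded terms are indeed negligible, and $\E G\to\infty$.

Now expand $\E|G|^2$ in the same way. The pairings that do not join the two traces add up to $|\E G|^2$. For any other pairing, \eqref{clifford} shows that the first trace vanishes unless the sets carried by the joining chords have empty symmetric difference. Given all but one of these sets, this has probability at most $1/\binom N{p'}\le e^{-\gamma p}$, where $p'$ is the size of the last set. With $g$ a standard Gaussian, the absolute values of the coefficients of all pairings add up to $3^r\,\E e^{2\beta g}=3^re^{2\beta^2}$. Since $\beta^2=o(p)$,
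\[
\E|G-\E G|^2\le3^re^{2\beta^2-\gamma p}\to0 .
\]
Hence $G/\E G\to1$ and $Z/\E Z\to1$ in probability, and \eqref{EGasym} gives both claims.
\end{proof}

\begin{Corollary}\label{sinh}
Suppose that $N^{10/21}\ll p\ll N^{1/2}$, and fix $y>0$. Let $\mathcal N(y)$ be the number of eigenvalues of $H$ that are at most $-E_*(1-\lambda^2y/2)$. Then, in probability,
\[
\frac{\mathcal N(y)}{2^{N/2-1}A_\lambda}\ \longrightarrow\ \int_0^y\sinh(2\pi\sqrt u)\,du .
\]
\end{Corollary}

\begin{proof}
Write the eigenvalues as $-E_*(1-\lambda^2u_i/2)$, and let $\nu_N$ give mass $1/(2^{N/2-1}A_\lambda)$ to each $u_i$. The first claim of Theorem \ref{syk} says that, for each $\sigma>0$,
\[
\int e^{-\sigma^2u/2}\,\nu_N(du)\to\mathcal Z_\sigma=\int_0^\infty e^{-\sigma^2u/2}\sinh(2\pi\sqrt u)\,du
\]
in probability. Every subsequence has a further subsequence along which this holds almost surely for all rational $\sigma^2>0$, and then for all $\sigma^2>0$ by convexity. By the continuity theorem for moment generating functions, $e^{-u}\nu_N(du)$ converges weakly along it to $e^{-u}\sinh(2\pi\sqrt u)\mathbf 1_{\{u>0\}}\,du$. It remains to integrate the bounded function $e^u\mathbf 1_{\{u\le y\}}$.
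\end{proof}

\section{Concluding Remarks}

Theorem \ref{main} describes the diagrams with $m$ of order $n^{3/2}$. We expect this window to separate two simpler regimes. For $n^{3/2}\ll m\ll n^2$, the limit should be the deterministic function $|\sin\pi(t-s)|/\pi$. For $m\ll n^{3/2}$, the chord distance, centered and divided by $\sqrt n$, should converge off the diagonal to the metric of the Brownian tree. We have not proved either statement.

The exponent $10/21$ in Theorem \ref{syk} comes from Lemma \ref{signs}, which treats all graphs alike, and it is unlikely to be sharp. The Schwarzian description is expected to hold even for fixed $p\ge4$, with different normalizing constants. That case is beyond the present argument, since the weight of a diagram is then no longer approximated by a function of its number of crossings.

Finally, Corollary \ref{sinh} counts exponentially many eigenvalues, and so it does not locate the smallest one. Is the smallest eigenvalue $-E_*(1+o(\lambda^2))$ in our range of $p$? It would also be interesting to find the analogue of Theorem \ref{main} for $q\to-1$, where the weights have both signs and a supersymmetric limit is expected.

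\begin{thebibliography}{99}
\bibitem{AP} H. Acan and B. Pittel, Formation of a giant component in the intersection graph of a random chord diagram, \emph{J. Combin. Theory Ser. B} 125 (2017), 33--79.
\bibitem{BAK} D. Bagrets, A. Altland and A. Kamenev, Sachdev--Ye--Kitaev model as Liouville quantum mechanics, \emph{Nuclear Phys. B} 911 (2016), 191--205.
\bibitem{BKM} A. Basu, P. K. Kothari and S. Midha, Sharp bounds on ground state energy of the SYK model, arXiv:2607.27185.
\bibitem{BLW} R. Bauerschmidt, I. Losev and P. Wildemann, Probabilistic definition of the Schwarzian field theory, arXiv:2406.17068.
\bibitem{BS} V. V. Belokurov and E. T. Shavgulidze, Exact solution of the Schwarzian theory, \emph{Phys. Rev. D} 96 (2017), 101701.
\bibitem{Bender} E. A. Bender, Central and local limit theorems applied to asymptotic enumeration, \emph{J. Combin. Theory Ser. A} 15 (1973), 91--111.
\bibitem{BINT} M. Berkooz, M. Isachenkov, V. Narovlansky and G. Torrents, Towards a full solution of the large $N$ double-scaled SYK model, \emph{JHEP} 03 (2019), 079.
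\bibitem{BNS} M. Berkooz, P. Narayan and J. Sim\'on, Chord diagrams, exact correlators in spin glasses and black hole bulk reconstruction, \emph{JHEP} 08 (2018), 192.
\bibitem{BKW} W. Bryc, A. Kuznetsov and J. Weso{\l}owski, Limits of random Motzkin paths with KPZ related asymptotics, \emph{Int. Math. Res. Not.} (2025).
\bibitem{Budd} T. Budd, Double-scaled SYK from boundary metrics of planar maps, arXiv:2607.01995.
\bibitem{Cotler} J. S. Cotler et al., Black holes and random matrices, \emph{JHEP} 05 (2017), 118.
\bibitem{ES} L. Erd\H{o}s and D. Schr\"oder, Phase transition in the density of states of quantum spin glasses, \emph{Math. Phys. Anal. Geom.} 17 (2014), 441--464.
\bibitem{FTW} R. Feng, G. Tian and D. Wei, Spectrum of SYK model, \emph{Peking Math. J.} 2 (2019), 41--70.
\bibitem{FN} P. Flajolet and M. Noy, Analytic combinatorics of chord diagrams, in \emph{Formal Power Series and Algebraic Combinatorics}, Springer, 2000, 191--201.
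\bibitem{Freedman} D. A. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975), 100--118.
\bibitem{GV} A. M. Garc\'ia-Garc\'ia and J. J. M. Verbaarschot, Analytical spectral density of the Sachdev--Ye--Kitaev model at finite $N$, \emph{Phys. Rev. D} 96 (2017), 066012.
\bibitem{GR} G. Gasper and M. Rahman, \emph{Basic Hypergeometric Series}, 2nd ed., Cambridge University Press, 2004.
\bibitem{He} Y. He, Free energy and spectral edge of the SYK model, arXiv:2607.18998.
\bibitem{Ismail} M. E. H. Ismail, \emph{Classical and Quantum Orthogonal Polynomials in One Variable}, Cambridge University Press, 2005.
\bibitem{ISV} M. E. H. Ismail, D. Stanton and G. Viennot, The combinatorics of $q$-Hermite polynomials and the Askey--Wilson integral, \emph{European J. Combin.} 8 (1987), 379--392.
\bibitem{KS} A. Kitaev and S. J. Suh, The soft mode in the Sachdev--Ye--Kitaev model and its gravity dual, \emph{JHEP} 05 (2018), 183.
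\bibitem{Liggett} T. M. Liggett, An invariance principle for conditioned sums of independent random variables, \emph{J. Math. Mech.} 18 (1968), 559--570.
\bibitem{Lin} H. W. Lin, The bulk Hilbert space of double scaled SYK, \emph{JHEP} 11 (2022), 060.
\bibitem{LS} H. W. Lin and D. Stanford, A symmetry algebra in double-scaled SYK, \emph{SciPost Phys.} 15 (2023), 234.
\bibitem{Losev} I. Losev, Probabilistic correlation functions of the Schwarzian field theory, arXiv:2406.17071.
\bibitem{MS} J. Maldacena and D. Stanford, Remarks on the Sachdev--Ye--Kitaev model, \emph{Phys. Rev. D} 94 (2016), 106002.
\bibitem{MTV} T. G. Mertens, G. J. Turiaci and H. L. Verlinde, Solving the Schwarzian via the conformal bootstrap, \emph{JHEP} 08 (2017), 136.
\bibitem{Riordan} J. Riordan, The distribution of crossings of chords joining pairs of $2n$ points on a circle, \emph{Math. Comp.} 29 (1975), 215--222.
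\bibitem{SW} D. Stanford and E. Witten, Fermionic localization of the Schwarzian theory, \emph{JHEP} 10 (2017), 008.
\bibitem{Touchard} J. Touchard, Sur un probl\`eme de configurations et sur les fractions continues, \emph{Canad. J. Math.} 4 (1952), 2--25.
\end{thebibliography}

\end{document}
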